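# Smoothness of CR maps of positive codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** *A CR map of class $C^{N-n+1}$ between smooth strictly pseudoconvex hypersurfaces of $\mathbb C^n$ and $\mathbb C^N$ is known to be smooth on a dense open set. We prove that it is smooth everywhere if $N<2n$, and that for $N\ge 2n$ no finite order of differentiability gives this conclusion.*

**Régularité des applications CR en codimension positive**

**Résumé.** *On détermine les dimensions pour lesquelles le principe de réflexion $C^\infty$ entre hypersurfaces strictement pseudoconvexes vaut en tout point.*

**Version française abrégée**

Soient $M\subset\mathbb C^n$ et $M'\subset\mathbb C^N$ des hypersurfaces lisses strictement pseudoconvexes, $2\le n<N$. Si $N<2n$, toute application CR de classe $C^{N-n+1}$ de $M$ dans $M'$ est partout $C^\infty$ (théorème A). Si $N\geq 2n$, pour tout entier $k$, tout fermé d'intérieur vide de la sphère est le support singulier d'un plongement CR de classe $C^k$ dans une hypersurface lisse strictement convexe (théorème B).

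## 1. Introduction and results

This note decides when the smooth reflection principle in positive codimension holds at every point.

Let $M\subset\mathbb C^n$ and $M'\subset\mathbb C^N$, $n\ge2$, be strictly pseudoconvex hypersurfaces of class $C^\infty$. Let $F:M\to M'$ be a CR map of class $C^{N-n+1}$. Its *singular support* is the set of points near which it is not $C^\infty$. Berhanu and Xiao [BX] proved that this closed set has no interior. The question left by their theorem is whether it is empty. Our first result is:

**THEOREM A.-** *If $n<N<2n$, every CR map $F:M\to M'$ of class $C^{N-n+1}$ is of class $C^\infty$ on all of $M$.*

The earlier results are as follows.

(a) For $N=n$, smoothness everywhere is classical [Fe, NWY]. For $N>n$ some initial regularity is needed, even between spheres [Do].

(b) For real analytic $M,M'$, analyticity on a dense open set is due to Forstnerič [Fo] for $C^\infty$ maps and to Huang [H1] for $C^{N-n+1}$ maps.

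(c) In the smooth category, Lamel and Mir [LM] extended [BX] to much more general manifolds, again on a dense open set.

(d) The exceptional set is known to be empty in some real analytic situations. These include maps between spheres [Fo, CS]. Pinchuk and Sukhov [PS] proved that a $C^\infty$ CR map between real analytic strictly pseudoconvex hypersurfaces is analytic everywhere if $N<2n$.

To our knowledge Theorem A is new even for $N=n+1$. It also lowers the hypothesis of [PS] from $C^\infty$ to $C^{N-n+1}$.

In all remaining dimensions the answer is negative, and the singular support is subject to no restriction other than that of [BX]. Denote by $\mathbb B^n$ the unit ball.

**THEOREM B.-** *Let $N\ge 2n$, $k\ge1$, and let $\Sigma\subset\partial\mathbb B^n$ be nonempty, closed and nowhere dense. There exist a strictly convex domain $D\subset\mathbb C^N$ with $C^\infty$ boundary, arbitrarily $C^\infty$-close to $\mathbb B^N$, and a proper holomorphic embedding $F:\mathbb B^n\to D$, of class $C^k$ on $\overline{\mathbb B^n}$, whose boundary map has singular support exactly $\Sigma$.*

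The proof of Theorem A rests on the idea of Coupet, Pinchuk and Sukhov [CPS]. One applies the Cauchy–Riemann operators to a minimal relation between CR functions. Its coefficients turn out to be CR, so they extend by reflection. Real relations thus force holomorphic ones. The hypersurfaces here are not analytic, so we apply this idea to a scaling limit of the Taylor remainder of $F$.

Scaling is Pinchuk's method and is used in [PS]. Deriving Hölder estimates from a Liouville theorem follows Simon [Si]. We also use the rank sequence of [BX] and Forstnerič's approach to rationality [Fo]. The two steps of Proposition 3 are related to Huang's lemma [H2] and to [CS] respectively. The building block of Theorem B is the juxtaposition [DA] of the identity and an automorphism of the ball.

## 2. Rational extension

Write $Z=(z,w)\in\mathbb C^{n-1}\times\mathbb C$ and $w=u+iy$. A dot denotes the bilinear product. In this section
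$$t=y-|z|^2,\qquad \mathbb S=\{t>0\},\qquad \mathbb H=\{t=0\},\qquad L_k=\partial_{z_k}+2i\bar z_k\partial_w .$$
The fields $L_k,\bar L_k$ annihilate $t$, commute with $\partial_w$, and are invariant under the Heisenberg translations. We fix integers $d\ge1$ and $K\ge d+3$, and put $\sigma=K-\frac12$.

A finite sum $\sum\bar z^\alpha V_\alpha(Z)$ with holomorphic $V_\alpha$ is called *polyanalytic*. Those of degree at most $\kappa$ in $\bar z$ are the solutions of the elliptic system $\partial_{\bar w}V=0$, $\partial_{\bar z}^\beta V=0$ for $|\beta|=\kappa+1$. They therefore satisfy Cauchy inequalities on polydiscs, with constants depending on $\kappa$.

Let $\mathcal A$ be the sheaf of continuous functions on $\mathbb H$ which locally extend to the side $t\le0$, continuously and holomorphically in $w$. It is a sheaf of rings, contains the real analytic functions, and contains the inverses of its nonvanishing sections. If $V$ is continuous on $t\ge0$ and holomorphic in $w$, then $\bar V\in\mathcal A$, with extension $\overline{V(z,\bar w+2i|z|^2)}$.

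**LEMMA 1.-** *(i) Let $V$ be polyanalytic on $\mathbb S$, with $|\partial_w^KV|\le Ct^{\sigma/2-K}$ on bounded sets. Then $L^\beta V$ and $\bar L^\beta V$ are continuous up to $\mathbb H$ for $|\beta|<\sigma$.*

*(ii) If a polyanalytic function is continuous up to $\mathbb H$ near a point, with boundary value in $\mathcal A$, its coefficients extend holomorphically through that point. In particular, continuous CR functions in $\mathcal A$ extend holomorphically.*

*Proof.-* (i) Translate the point under consideration to $(0,it)$ and use a polydisc of radii $c\sqrt t$ in $z$ and $ct$ in $w$. This gives
$$|\partial_w^KL^\beta V|+|\partial_w^K\bar L^\beta V|\le Ct^{(\sigma-|\beta|)/2-K}.$$
Now integrate $K$ times in $y$.

(ii) By Morera's theorem, $V$ extends continuously to a polydisc, holomorphically in $w$. Take the polydisc thin in $z$. For a test function $\psi(z)$ and $|\beta|=\kappa+1$, the integral of $V\partial_{\bar z}^\beta\psi$ in $z$ is holomorphic in $w$. It vanishes on an open set, hence identically. So the extension is polyanalytic. For a CR function, apply this to its Lewy extension. ∎

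The limits that arise in Section 3 are pairs consisting of a holomorphic map $G:\mathbb S\to\mathbb C^N$ and a polyanalytic function $U=\sum\bar z^\alpha H_\alpha$ on $\mathbb S$, with the following properties.

**(P1)** On bounded sets $|\partial_w^KG|\le Ct^{\sigma/2-K}$ and $|H_\alpha|\le Ct^{-C}$. On each line $\mathbb H\cap\{z=\text{const}\}$, in the sense of distributions,
$$G\cdot\bar G+U+\bar U=0.\tag{1}$$

**(P2)** The function $1$, the components of $G$, and the $H_\alpha$ with $|\alpha|\ge2$ span a space of dimension at most $d+1$ over the field $\mathbb C(Z)$ of rational functions.

**(P3)** $H_\alpha$ is a polynomial for $|\alpha|>K$.

**(P4)** $G$ is the sum of a polynomial map and a map with values in a subspace of dimension $d$.

**LEMMA 2.-** *Under (P1) and (P2), $G$ and all the $H_\alpha$ are rational.*

*Proof.-* (a) *Boundary values.* By the Hardy–Littlewood lemma, $G(z,\cdot)$ is $C^{\sigma/2}$ up to the boundary, locally uniformly in $z$. The harmonic function $2\operatorname{Re}U(z,\cdot)$ has boundary value $-|G|^2$. Subtract the Poisson integral of a cut-off of this boundary value, and reflect the difference. We obtain $|\partial_w^KU|\le Ct^{\sigma/2-K}$ on bounded sets. Lemma 1(i) now applies to $G$ and $U$, and on $\mathbb H$
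$$G\cdot\overline{L^\beta G}+\partial_{\bar z}^\beta U=-\overline{L^\beta U}\in\mathcal A,\qquad |\beta|\le d+2.\tag{2}$$

Among the $H_\alpha$ with $|\alpha|\ge2$, choose a basis $\Psi_1,\dots,\Psi_e$ of their span modulo $\mathbb C(Z)$. Then $e\le d$ and
$$\sum_{|\alpha|\ge2}\chi^\alpha H_\alpha=B_0+\sum_{i=1}^eB_i\Psi_i,\qquad B_i\in\mathbb C(Z)[\chi].$$
Consider the span over $\mathbb C(Z,\chi)$ of the rows $\partial_\chi^\beta(B_1,\dots,B_e)$, $2\le|\beta|\le l$. It grows strictly with $l$ until it becomes stationary. By Taylor's formula, the final span contains all the coefficient rows of $(B_1,\dots,B_e)$, so it has dimension $e$. This dimension is therefore reached for $l=e+1$.

By Cramer's rule, the $\Psi_i$ are combinations of $1$ and the $\partial_{\bar z}^\beta U$, $|\beta|\le d+1$, with coefficients rational in $(Z,\bar z)$. Hence the $H_\alpha$, $|\alpha|\ge2$, are continuous up to a dense open subset of $\mathbb H$.

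(b) *Extension through one point.* Consider representations, on nonempty open sets $\omega\subset\mathbb H$, of the form
$$G=g_0+\sum_{i=1}^rg_i\Phi_i,\qquad H_\alpha=h_{\alpha0}+\sum_{i=1}^rh_{\alpha i}\Phi_i\quad(|\alpha|\ge2),$$
where the $\Phi_i$ are continuous CR functions and $g_i,h_{\alpha i}$ are holomorphic near $\omega$. By (a) and (P2) there is one with $r\le d$. Choose one with $r$ minimal. Put
$$f_i=g_i\cdot\bar G+\sum_{|\alpha|\ge2}\bar z^\alpha h_{\alpha i},\qquad f=(f_1,\dots,f_r).$$
For $2\le|\beta|\le d+2$, the entries of $\bar L^\beta f$ lie in $\mathcal A$. By (2), so does $\bar L^\beta f\cdot\Phi$. Let $E_l$ be the pointwise span of the rows $\bar L^\beta f$, $2\le|\beta|\le l$.

Suppose $E_2\neq0$ somewhere. After shrinking $\omega$, the spaces $E_2,\dots,E_{r+2}$ have constant positive dimensions. Thus $E_l=E_{l+1}$ for some $l\le r+1$. Choose a basis of $E_l$ among the rows and multiply it by the inverse of a nonsingular maximal square block.

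Let $\lambda$ be a row of the new basis. Its entries and $\lambda\cdot\Phi$ lie in $\mathcal A$. Each $\bar L_k\lambda$ lies in $E_l$ and vanishes in the columns of the block, so it is zero. By Lemma 1(ii), $\lambda$ and $\lambda\cdot\Phi$ extend holomorphically. One entry of $\lambda$ equals $1$, so one of the $\Phi_i$ can be eliminated. This contradicts minimality.

Hence $E_2=0$. The functions $\bar L_kf_i$ and $f_i-\sum_k\bar z_k\bar L_kf_i$ are then CR and belong to $\mathcal A$. It follows that $g_i\cdot\bar G$ is real analytic for $1\le i\le r$. But $G-g_0$ lies pointwise in the span of $g_1,\dots,g_r$. Inverting the Gram matrix of a local basis of this span, we find that $G$ is real analytic on an open subset of $\mathbb H$. There $U=-|G|^2-\bar U\in\mathcal A$. By Lemma 1(ii), $G$ and all the $H_\alpha$ extend holomorphically through a point of $\mathbb H$.

(c) *Rationality.* Complexify (1) at that point. With independent variables $(Z,\chi)$ and $\zeta=(\chi,\,w-2iz\cdot\chi)$, we get
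$$G(Z)\cdot\bar G(\zeta)+\sum\chi^\alpha H_\alpha(Z)+\sum z^\alpha\bar H_\alpha(\zeta)=0.\tag{3}$$
Let $\mathcal F$ be the field generated by $z$ and the meromorphic germs in $\zeta$. It contains $\mathbb C(Z,\chi)$ and is stable under the $\partial_{\chi_k}$.

An element of $\mathcal F$ independent of $\chi$ lies in $\mathbb C(Z)$. Indeed, $\zeta$ is constant when $\chi$ is fixed and $Z$ moves in a direction $(v,2iv\cdot\chi)$. Near a generic point the element is therefore rational on all lines with such directions, and these directions span $\mathbb C^n$ as $v,\chi$ vary. A holomorphic function which is rational in each variable separately is rational [BM, Ch. IX].

Consequently, functions of $Z$ which are linearly independent over $\mathbb C(Z)$ remain so over $\mathcal F$. To see this, differentiate in $\chi$ a shortest relation with one coefficient equal to $1$. All its coefficients must be independent of $\chi$.

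Now take a basis $1,\Phi_1,\dots,\Phi_r$ over $\mathbb C(Z)$ of the span of $1$, the components of $G$, and all the $H_\alpha$. Expand as in (b), this time with rational $g_i,h_{\alpha i}$. Equation (3) gives
$$g_i(Z)\cdot\bar G(\zeta)+\sum_\alpha\chi^\alpha h_{\alpha i}(Z)=0,\qquad 1\le i\le r.$$
The Gram matrix argument shows that $G$ is rational. Then $g_i=0$ for $i\ge1$, so $h_{\alpha i}=0$ for $i\geq 1$, and the $H_\alpha$ are rational too. ∎

**PROPOSITION 3.-** *If (P1)–(P4) hold and $d\le n-1$, then $G$ is a polynomial map.*

*Proof.-* Suppose that $G$ has a pole of order $l\ge1$ along an irreducible hypersurface $S=\{q=0\}$, and put $\widetilde G=q^lG$. The map $(Z,\chi)\mapsto\zeta$ is dominant on $S\times\mathbb C^{n-1}$, because distinct points $Z$ give distinct hyperplanes. So the functions of $\zeta$ in (3) are regular at a generic point of $S\times\mathbb C^{n-1}$. Differentiate (3) $K+1$ times in $\chi$, multiply by $q(Z)^l$, and use (P3). For generic $Z\in S$ we find that
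$$\chi\mapsto\widetilde G(Z)\cdot\bar G(\chi,w-2iz\cdot\chi)\ \text{ is a polynomial of degree at most }K.\tag{4}$$

(a) For $Z\in\mathbb P^n$, let $Z^\perp$ be its polar hyperplane for the Hermitian form defining $\mathbb H$. We claim that $S$ is the affine part of $W^\perp$ for some $W\in\mathbb H$.

Suppose not, and let $\widehat S$ be the projective closure of $S$. No $W\in\widehat S$ satisfies $\widehat S\subset W^\perp$. Such a point would be isotropic, and the only isotropic point outside $\mathbb H$ has the hyperplane at infinity as its polar.

Let $Y\subsetneq\widehat S$ be an algebraic subset containing the points at infinity, the points where $\widetilde G$ is singular or zero, and the points where (4) fails. By (P4), the values of $\widetilde G$ on $\widehat S\setminus Y$ span a space $E$ of dimension at most $n-1$.

Choose successively generic points $Z_1,\dots,Z_{n-1}\in\widehat S\setminus Y$. Then the vectors $\widetilde G(Z_k)$ span $E$. Moreover, each $Z_k^\perp$ contains no component of $Y\cap Z_1^\perp\cap\dots\cap Z_{k-1}^\perp$. Since $\dim Y\le n-2$, the intersection $\bigcap_k Z_k^\perp$ misses $Y$. Since $\dim\widehat S=n-1$, it meets $\widehat S$ at some point $W$.

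Multiply (4), for $Z=Z_k$, by $\bar q(\zeta)^l$ and evaluate at $\zeta=\bar W$. We get $\widetilde G(Z_k)\cdot\overline{\widetilde G(W)}=0$ for all $k$. The nonzero vector $\widetilde G(W)\in E$ is thus orthogonal to $E$, which is absurd. The claim follows.

(b) After a Heisenberg translation, $S=\{w=0\}$. By (a), no other polar component passes through $0$. Hence
$$G=\sum_{k\ge-l}g_k(z)w^k$$
near $0$, with $w^lG$ holomorphic. Let $g\ne0$ be the lowest homogeneous part of $g_{-l}$, and let $e$ be its degree.

By (P1), $(\partial_w^KG)(\lambda z,\lambda^2w)=O(\lambda^{\sigma-2K})$ as $\lambda\downarrow0$, for each $(z,w)\in\mathbb S$. The expansion of $\partial_w^KG$ contains a nonzero multiple of $g(z)w^{-l-K}$. Therefore
$$e\ge\sigma+2l>K+l.$$

On the other hand, (4) shows that the holomorphic germ
$$g_{-l}(z)\cdot\sum_{k\ge-l}\bar g_k(\chi)(-2iz\cdot\chi)^{k+l}$$
has degree at most $K+l$ in $\chi$. Its part of bidegree $(e,e)$ is $g(z)\cdot\bar g(\chi)\ne0$. So $e\le K+l$, a contradiction. ∎

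## 3. Scaling of the mapping equation

Let $F$ be as in Theorem A, and put $d=N-n$. We work on a small connected piece of $M$ on which $F$ is not constant. Write $M=\{t=0\}$, where now $t=y-\varphi(z,u)$ and $t>0$ is the pseudoconvex side. The map $F$ extends holomorphically to this side and is $C^{d+1}$ up to $M$ (Lewy's theorem, see [BER]).

Let $\rho'\in C_c^\infty(\mathbb C^N)$ be a strictly plurisubharmonic defining function of $M'$ near the image. The maximum principle on attached discs and the Hopf lemma show that $\rho'\circ F$ is a $C^2$ defining function of $M$. Comparing Levi forms, we see that $dF$ is injective on complex tangent spaces.

For $K\ge2d+2$ and $\sigma=K-\frac12$, consider the property
$$|\partial_w^KF|\le Ct^{\sigma/2-K}\quad\text{near each point of }M.\tag{$R_K$}$$
Note that $K\ge d+3$, as required in Section 2.

For $p\in M$ there is a change of coordinates
$$\Theta_p(z,w)=\big(A_p(z-z_p),\ c_p(w-w_p)+q_p(z-z_p)\big),\qquad c_p=1-i\varphi_u(p),$$
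with $\deg q_p\le2$, depending smoothly on $p$, which sends $p$ to $0$ and $M$ to
$$y=\varphi_p(z,u)=|z|^2+O(|z|^3+|z||u|+u^2).$$
It preserves $\partial_w$ up to a constant factor.

Given a convergent sequence $p_j\in M$ and numbers $\delta=\delta_j\to0$, put
$$\Lambda_j(Z)=\Theta_{p_j}^{-1}(\delta z,\delta^2w),\qquad t_j=y-\delta^{-2}\varphi_{p_j}(\delta z,\delta^2u),$$
$$\|Z\|=1+|z|+|w|^{1/2},\qquad \Omega_j=\{t_j>0,\ \|Z\|<c/\delta\}.$$
On $\Omega_j$ we have $t_j\asymp\delta^{-2}t\circ\Lambda_j$, $t_j\le C\|Z\|^2$ and $|\nabla_zt_j|\le C\|Z\|$. The hypersurfaces $M_j=\{t_j=0\}$ converge smoothly to $\mathbb H$, and we use $(z,u)$ as coordinates on all of them.

All constants and all degree bounds below are independent of $j$. The constant $c$ may be decreased finitely many times. We give $z,\bar z$ weight $1$ and $w$ weight $2$, and write $[\gamma]$ for the weight of a multi-index.

**LEMMA 4.-** *Let $\nu>0$, $m\in\mathbb N$, and $s<m$ with $s\notin\{0,1,2,\dots\}$. Let $h_j$ be holomorphic on $\Omega_j$, with*
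$$|h_j|\le C\delta^{-\nu},\qquad|\partial_w^mh_j|\le Ct_j^{s-m}\|Z\|^{\nu-2s}.$$
*Let $T_j$ be the part of weight at most $\nu$ of the Taylor series of $h_j$ at $(0,i)$. Then*
$$|\partial_w^l(h_j-T_j)|\le C\|Z\|^C(1+t_j^{s-l}),\qquad 0\le l\le m.$$

*Proof.-* Consider the convex set
$$\Gamma_j=\{C_1(|z|^2+|u|)\le y,\ 1\le y\le c_1\delta^{-2}\},$$
with $C_1$ large and $c_1$ small. Each of its points is the center of a polydisc in $\Omega_j$, with radii comparable to $\sqrt y$ and $y$, on which $t_j\asymp\|Z\|^2\asymp y$. The Cauchy inequalities give
$$|\partial^\gamma\partial_w^lh_j|\le C_\gamma\, y^{(\nu-[\gamma])/2-l}$$
on all of $\Gamma_j$ for $l=m$, and on its top face for all $l\le m$.

If $[\gamma]>\nu$, downward integration extends this inequality to $\Gamma_j$ for $l=m-1,\dots,0$. Thus each derivative of $h_j-T_j$ of weight greater than $\nu$ is bounded on $\Gamma_j$. The other derivatives vanish at $(0,i)$, so they are $O(y^C)$ on $\Gamma_j$.

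After decreasing $c$, each $Z\in\Omega_j$ is joined to $\Gamma_j$ by an upward vertical segment of length $O(\|Z\|^2)$. Integrating the bound for $\partial_w^m(h_j-T_j)$ along this segment finishes the proof. ∎

**PROPOSITION 5.-** *$(R_K)$ implies $(R_{K+1})$.*

*Proof.-* (a) *Choice of scales.* Fix $p_0\in M$. The function $\mu=t^{K-\sigma/2}|\partial_w^KF|$ is bounded on the side $t>0$ of a ball $|Z-p_0|<2r_0$. Put
$$\varrho(Z)=(r_0-|Z-p_0|)_+,\qquad I_\eta=\sup\frac{\varrho\,\mu}{\sqrt t+\eta}\quad(\eta>0).$$
If $I_\eta$ stays bounded as $\eta\to0$, then $\mu\le C\sqrt t$ near $p_0$, and one Cauchy inequality gives $(R_{K+1})$ there.

Assume instead that $I_{\eta_j}\to\infty$. Choose $Z_j$ at which the quotient is at least $I_{\eta_j}/2$, and set
$$\delta=\sqrt{t(Z_j)},\qquad\mu_j=\mu(Z_j),\qquad\varrho_j=\varrho(Z_j),\qquad\varepsilon=\mu_j\delta^\sigma.$$
Then $\delta=o(\varrho_j\mu_j)$. In particular,
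$$\delta\to0,\qquad\delta^{K+1/2}=o(\varepsilon),\qquad\varepsilon=O(\delta^{K-1/2}).\tag{5}$$

If $|Z-Z_j|\le\varrho_j/2$, the choice of $Z_j$ gives $\mu(Z)\le4\mu_j(1+\sqrt{t(Z)}/\delta)$. At the other points,
$$\mu(Z)\le C\le C\varrho_j\mu_j/\delta\le 2C\mu_j|Z-Z_j|/\delta.$$
Let $p_j=Z_j-(0,i\delta^2)\in M$. We pass to subsequences freely, so we may assume that $p_j\to p$. The maps $f_j=\varepsilon^{-1}F\circ\Lambda_j$ satisfy on $\Omega_j$
$$|f_j|\le C\delta^{-K-1/2},\qquad|\partial_w^Kf_j|\le Ct_j^{\sigma/2-K}\|Z\|.$$
Also $|\partial_w^Kf_j|\asymp1$ at $(0,ic_{p_j})$, and these points converge in $\mathbb S$.

Apply Lemma 4 with $\nu=K+\frac12$, $m=K$ and $s=\sigma/2>1$. We obtain
$$F\circ\Lambda_j=P_j+\varepsilon G_j,\qquad|G_j|+|\partial_wG_j|\le C\|Z\|^C,$$
where $P_j$ is the Taylor polynomial of weight at most $K$ at $(0,i)$. By Montel's theorem $G_j\to G$ on $\mathbb S$. The bound on $\partial_wG_j$ makes the boundary values converge locally uniformly as well. We have
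$$\partial_w^KG\not\equiv0,\qquad|\partial_w^KG|\le C(y-|z|^2)^{\sigma/2-K}\|Z\|.$$
The last bound tends to $0$ as $y\to\infty$ with $z,u$ fixed. Hence **$G$ is not a polynomial map**. We shall contradict Proposition 3 by constructing $U$.

(b) *Expansion of the equation.* In the coordinates $\Theta_{p_j}$, before dilation, $(R_K)$ and the Cauchy inequalities give, after $K$ integrations,
$$|\partial^\gamma F(0,iy)|\le C\big(1+y^{(\sigma-[\gamma])/2}\big).$$
So a monomial of weight $e$ in $P_j$ has coefficient $O(\delta^e)$ if $e<K$, and $O(\delta^{K-1/2})$ if $e=K$.

Choose linear coordinates in $\mathbb C^N$ in which the complex Hessian of $\rho'$ at $F(p)$ is the identity. Taylor's formula gives on $M_j$
$$0=\rho'(P_j)+2\varepsilon\operatorname{Re}\big(\partial\rho'(P_j)\cdot G_j\big)+\varepsilon^2Q_j.\tag{6}$$
Here $|Q_j|\le C|G_j|^2$, and $Q_j\to|G|^2+2\operatorname{Re}Q(G)$ locally uniformly, for a holomorphic quadratic form $Q$.

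We replace the coefficients of (6) by polynomials in $(z,\bar z,w)$. First replace $\rho'$ and $\partial\rho'$ by their Taylor polynomials at $P_j(0)$. Next solve $y=\varphi_{p_j}(z,u)$ formally for $\bar w$. This yields a series in $(z,\bar z,w)$ whose terms have weight at least $2$. Truncate it, dilate, and substitute it for $\bar w$ in $\overline{P_j}$.

Since $P_j-P_j(0)=O(\delta\|Z\|^K)$, sufficiently high fixed orders of truncation give polynomials $a,b$ (depending on $j$) of bounded degree with
$$|\partial\rho'(P_j)-a|+|\rho'(P_j)-b|\le C\delta^{2K+1}\|Z\|^C\quad\text{on }M_j.\tag{7}$$

A monomial of weight $e$ in $a$ involves at most $\lfloor e/K\rfloor$ factors coming from the weight $K$ parts of $P_j$ and $\overline{P_j}$. Its coefficient is therefore $O(\delta^{e-\lfloor e/K\rfloor/2})$. Write $a=\sum\bar z^\alpha a_\alpha(Z)$. Coefficientwise, using (5),
$$\delta^{-|\alpha|}a_\alpha\to\ell_\alpha\ \ (|\alpha|\le1),\qquad a_\alpha=O(\delta^2)\ \ (|\alpha|\ge2),\qquad a_\alpha=o(\varepsilon)\ \ (|\alpha|>K).\tag{8}$$
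The $\ell_\alpha$ are the constant linear forms $\partial\rho'(F(p))$ and $\xi\mapsto\xi\cdot\overline{X_k}$, where $X_1,\dots,X_{n-1}$ is a basis of $dF(T_p^{1,0}M)$. These $n$ forms are independent, since the $X_k$ lie in the kernel of the first.

Set
$$U_j=\varepsilon^{-1}a\cdot G_j+\tfrac12\varepsilon^{-2}b=\sum_{|\alpha|\le\kappa}\bar z^\alpha h_{\alpha j},$$
where $\kappa\ge1$ is fixed. By (5)–(7), for some fixed $\nu$ we have $|U_j|+\sum|h_{\alpha j}|\le C\delta^{-\nu}$ on $\Omega_j$, and on $M_j$
$$|\operatorname{Re}U_j|\le C\|Z\|^\nu,\qquad2\operatorname{Re}U_j\to-|G|^2-2\operatorname{Re}Q(G)\ \text{ locally uniformly}.\tag{9}$$

(c) *Compactness modulo polynomials.* The Poisson kernel $\mathcal P$ of a smoothly bounded Jordan domain satisfies
$$|\partial_w^m\mathcal P(w,w')|\le C_m|w-w'|^{-m-1},$$
uniformly over $C^\infty$-compact families of domains. This follows from the case of the disc by the Kellogg–Warschawski theorem.

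Fix a small smooth Jordan domain in the upper half-plane whose boundary contains a real interval about $0$. Its images under $u+iy\mapsto u+i(y+\varphi_{p_j}(\delta z,u))$ lie in such a family. Dilate them by $\delta^{-2}$ and apply the Poisson formula to the harmonic functions $\operatorname{Re}U_j(z,\cdot)$. For fixed $m>\nu$, after decreasing $c$, we get
$$|\partial_w^mU_j(Z)|\le C\int_{(z,w')\in M_j}\frac{\|(z,w')\|^\nu}{|w-w'|^{m+1}}\,|dw'|+C\delta^{2m-\nu}\le C\|Z\|^\nu t_j^{-m}.$$

The coefficients of $U_j$ are recovered from
$$\alpha!\,h_{\alpha j}=\sum_\beta\frac{(-\bar z)^\beta}{\beta!}\,\partial_{\bar z}^{\alpha+\beta}U_j.$$
The polyanalytic Cauchy inequalities in $z$, with radius comparable to $t_j/\|Z\|$, thus give
$$|\partial_w^mh_{\alpha j}|\le Ct_j^{-\kappa-m}\|Z\|^{\nu+2\kappa}.$$
Lemma 4, with $s=-\kappa$, provides polynomials $T_{\alpha j}$ of bounded degree, with coefficients $O(\delta^{-\nu})$, such that $H_{\alpha j}=h_{\alpha j}-T_{\alpha j}$ is $O(t_j^{-\kappa})$ on bounded sets. We may assume that $H_{\alpha j}\to H_\alpha$ on $\mathbb S$. By construction,
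$$H_{\alpha j}=\varepsilon^{-1}a_\alpha\cdot G_j+\text{a polynomial of bounded degree}.\tag{10}$$

For fixed $z$, the boundary values of $H_{\alpha j}$ converge as distributions in $u$, because their primitives in $w$ of order $\kappa+2$ converge locally uniformly up to the boundary.

On bounded parts of $M_j$ we have $2\operatorname{Re}\sum\bar z^\alpha T_{\alpha j}=\pi_j(z,\bar z,u)+o(1)$, with real polynomials $\pi_j$ of bounded degree. This is seen by replacing $\varphi_{p_j}$ with a Taylor polynomial of high fixed order. By (9), $\pi_j$ converges as a distribution on every line $z=\text{const}$. Since the degrees are bounded, $\pi_j$ converges to a polynomial $\pi$. Therefore $G$ and
$$U=\sum\bar z^\alpha H_\alpha+Q(G)+\tfrac12\pi(z,\bar z,w-i|z|^2)$$
satisfy (P1). The last two terms change the $H_\alpha$ with $\alpha\neq0$ only by polynomials, so they play no role in (P2)–(P4).

(d) *The remaining properties.* For $|\alpha|>K$, (8) and (10) show that $H_\alpha$ is a limit of polynomials of bounded degree. This is (P3).

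For $|\alpha|\le1$, multiply (10) by $\varepsilon\delta^{-|\alpha|}$, which tends to $0$. In the limit, $\ell_\alpha(G)$ is a polynomial. The $n$ forms $\ell_\alpha$ are independent, so (P4) holds.

Complete these forms to a basis by forms $\ell'_1,\dots,\ell'_d$. The determinant $\Delta_j$ of the rows $\delta^{-|\beta|}a_\beta$ ($|\beta|\le1$) and $\ell_i'$ tends to a nonzero constant $\Delta$. For $|\alpha|\ge2$, Cramer's rule and (8) give
$$\Delta_ja_\alpha=\sum_{|\beta|\le1}c_{\alpha\beta}\,a_\beta+\sum_{i=1}^de_{\alpha i}\,\ell'_i,$$
where $c_{\alpha\beta},e_{\alpha i}$ are polynomials of bounded degree and $c_{\alpha\beta}=O(\delta)$. The function $\Delta_jH_{\alpha j}-\sum c_{\alpha\beta}H_{\beta j}$ tends to $\Delta H_\alpha$. By (10), it is a combination of $1,\ell_1'(G_j),\dots,\ell'_d(G_j)$ with polynomial coefficients of bounded degree.

Any $d+2$ such combinations satisfy a nontrivial linear relation with polynomial coefficients of bounded degree. Normalize this relation and pass to the limit. We find that any $d+2$ of the functions $1$, $\ell_i'(G)$, $H_\alpha$ ($|\alpha|\ge2$) are dependent over $\mathbb C(Z)$. Since the $\ell_\alpha(G)$ are polynomials, this is (P2).

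As $d\le n-1$, Proposition 3 shows that $G$ is a polynomial map. This contradicts (a). ∎

## 4. Proofs of the theorems

*Proof of Theorem A.-* The statement is local and is trivial where $F$ is locally constant, so we use the setting of Section 3. Since $\partial_w^{d+1}F$ is locally bounded, the Cauchy inequalities give $(R_{2d+2})$. By Proposition 5, $(R_K)$ holds for all $K\ge2d+2$.

Given a multi-index $\gamma$, choose $K$ with $\sigma/2>|\gamma|$. Near each point of $M$,
$$|\partial_w^K\partial^\gamma F|\le Ct^{\sigma/2-|\gamma|-K}.$$
After $K$ integrations in $y$, we see that $\partial^\gamma F$ is locally bounded up to $M$. This holds for every $\gamma$, so $F$ is $C^\infty$ up to $M$. ∎

*Proof of Theorem B.-* Let $p\in\partial\mathbb B^n$, $0<\delta<\frac12$ and $\lambda=1-\delta$. In unitary coordinates $Z=(Z_1,Z')$ with $p=(1,0)$, put
$$E_{p,\delta}(Z)=\frac{\big(\delta(1+Z_1),\ \sqrt{1-\lambda^2}\,Z'\big)}{1-\lambda Z_1}.$$
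We use four properties of this map.

1. The map $p-E_{p,\delta}$ is an automorphism of $\mathbb B^n$. Thus $|E_{p,\delta}-p|<1$ in the ball, and $|E_{p,\delta}-p|=1$ on the sphere.
2. As $\delta\to0$, $E_{p,\delta}\to0$ with all derivatives on compact subsets of $\overline{\mathbb B^n}\setminus\{p\}$.
3. We have $\|E_{p,\delta}\|_{C^k(\overline{\mathbb B^n})}\le C\delta^{-k}$. Indeed, $|1-\lambda Z_1|\ge\max(\delta,|Z'|^2/2)$ on the closed ball.
4. For small $\delta$, the derivative of order $k+1$ of $\theta\mapsto E_{p,\delta}(e^{i\theta}p)$ at $0$ has norm at least $c\delta^{-k-1}$. This is seen on the first component.

Since $\Sigma$ is closed and nowhere dense, there are distinct points $p_j\in\partial\mathbb B^n\setminus\Sigma$ whose set of accumulation points is $\Sigma$. Choose real functions $\chi_j\in C_c^\infty(\mathbb C^n)$, equal to $1$ near $p_j$, with pairwise disjoint supports whose diameters tend to $0$. For numbers $\delta_j>0$, put $E_j=E_{p_j,\delta_j}$, $r_j=\delta_j^{k+1/2}$ and
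$$g=\sum r_jE_j,\qquad a=\sum(1-\chi_j)\,r_jE_j,\qquad b=\sum\chi_jr_jp_j.$$

Let the $\delta_j$ decrease sufficiently fast. By property 3, the series $g$ converges in $C^k(\overline{\mathbb B^n})$. By property 2, the series $a$ converges in $C^\infty(\overline{\mathbb B^n})$. The series $b$ converges in $C^\infty(\mathbb C^n)$. Both $a$ and $b$ can be made arbitrarily small in the $C^\infty$ topology. Using a continuous extension operator, extend $a$ to a small smooth map with compact support in $\mathbb C^n$.

Since $N-n\ge n$, we may regard $g,a,b$ as maps into $\mathbb C^{N-n}$. For $(Z,\xi)\in\mathbb C^n\times\mathbb C^{N-n}$ define
$$\rho'(Z,\xi)=|Z|^2+|\xi-a(Z)-b(Z)|^2-|b(Z)|^2-1,\qquad D=\{\rho'<0\}.$$
The domain $D$ is an arbitrarily small $C^\infty$ perturbation of $\mathbb B^N$, so it is strictly convex.

Let $F(Z)=(Z,g(Z))$. We have $g-a-b=\sum\chi_jr_j(E_j-p_j)$, and the supports are disjoint. Hence
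$$\rho'(F(Z))=|Z|^2-1+\sum_j\chi_j^2r_j^2\big(|E_j-p_j|^2-1\big).$$
By property 1, this is negative in the ball and zero on the sphere. So $F$ is a proper holomorphic embedding of $\mathbb B^n$ into $D$, of class $C^k$ up to the boundary.

Outside $\Sigma$ the sum $g-a=\sum\chi_jr_jE_j$ is locally finite, so $F$ is smooth there. Near $p_j$ we have $g=a+r_jE_j$. By property 4, the derivative of order $k+1$ of $\theta\mapsto g(e^{i\theta}p_j)$ at $0$ has norm at least $c\delta_j^{-1/2}-C$, which tends to infinity. Every point of $\Sigma$ is an accumulation point of the $p_j$. The boundary map is therefore not $C^{k+1}$ near any point of $\Sigma$. ∎

## References

[BER] M. S. Baouendi, P. Ebenfelt, L. P. Rothschild, *Real submanifolds in complex space and their mappings*, Princeton Univ. Press, 1999.

[BX] S. Berhanu, M. Xiao, On the $C^\infty$ version of the reflection principle for mappings between CR manifolds, *Amer. J. Math.* 137 (2015).

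[BM] S. Bochner, W. T. Martin, *Several complex variables*, Princeton Univ. Press, 1948.

[CS] J. A. Cima, T. J. Suffridge, Boundary behavior of rational proper maps, *Duke Math. J.* 60 (1990).

[CPS] B. Coupet, S. Pinchuk, A. Sukhov, Analyticité des applications CR, *C. R. Acad. Sci. Paris* 329 (1999).

[DA] J. P. D'Angelo, *Several complex variables and the geometry of real hypersurfaces*, CRC Press, 1993.

[Do] A. Dor, Proper holomorphic maps between balls in one co-dimension, *Ark. Mat.* 28 (1990).

[Fe] C. Fefferman, The Bergman kernel and biholomorphic mappings of pseudoconvex domains, *Invent. Math.* 26 (1974).

[Fo] F. Forstnerič, Extending proper holomorphic mappings of positive codimension, *Invent. Math.* 95 (1989).

[H1] X. Huang, On the mapping problem for algebraic real hypersurfaces in the complex spaces of different dimensions, *Ann. Inst. Fourier* 44 (1994).

[H2] X. Huang, On a linearity problem for proper holomorphic maps between balls in complex spaces of different dimensions, *J. Differential Geom.* 51 (1999).

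[LM] B. Lamel, N. Mir, On the $C^\infty$ regularity of CR mappings of positive codimension, *Adv. Math.* 335 (2018).

[NWY] L. Nirenberg, S. Webster, P. Yang, Local boundary regularity of holomorphic mappings, *Comm. Pure Appl. Math.* 33 (1980).

[PS] S. Pinchuk, A. Sukhov, Extension of CR maps of positive codimension, *Proc. Steklov Inst. Math.* 253 (2006).

[Si] L. Simon, Schauder estimates by scaling, *Calc. Var. Partial Differential Equations* 5 (1997).
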